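\documentclass[reqno,oneside]{amsart}

\usepackage{amssymb,amsmath,amsfonts,mathtools,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)},itemsep=3pt,leftmargin=2em}

\def\Ac{\mathcal A}
\def\Bc{\mathcal B}
\def\Kc{\mathcal K}
\def\Xc{\mathcal X}
\def\veps{\varepsilon}

\begin{document}

\title[Classification and chaos for the LSW equation]{Classification of coarsening solutions and chaos in the Lifshitz--Slyozov--Wagner equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We classify the finite-mass coarsening solutions of the Lifshitz--Slyozov--Wagner equation, with no assumption on the tail of the size distribution. The classifying object is the number $N(t)$ of aggregates that survive at time $t$. Every nonincreasing function $N$ tending to zero has a critical mass: there is exactly one solution with this number of aggregates for each mass up to the critical one, and none above it. We compute the critical mass up to universal constants, which characterizes all possible coarsening laws, and we show that every solution with unbounded support is critical. In the coordinate $N$ the rescaled dynamics is a shift, and the smooth Lifshitz--Slyozov profile is the critical state of the law $N=c/t$. We also prove that the model is chaotic in the sense proposed by Niethammer and Pego in 1999, and we answer in the negative their question of whether the mean field must tend to zero. The proofs treat the time-reversed equation as an inflow boundary value problem, which turns out to preserve order.
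\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The Lifshitz--Slyozov equation and its late stage}

This paper describes the ways in which a population of aggregates can coarsen in the classical theory of Ostwald ripening \cite{LS,Wagner}. In that theory the distribution $f(t,x)$ of aggregates of size $x$ solves
\begin{equation}\label{eq:transport}
\frac{\partial f}{\partial t}+\frac{\partial}{\partial x}\big[(u(t)x^{1/3}-1)f\big]=0\,,\qquad t>0\,,\ x\in(0,\infty)\,.
\end{equation}
The mean field $u$ is determined by the conservation of a mass $\rho>0$, in one of the two forms
\begin{equation}\label{eq:constraints}
\text{(LS)}\quad u(t)+\int_0^\infty xf\,dx=\rho\,,\qquad\qquad \text{(LSW)}\quad \int_0^\infty xf\,dx=\rho\,.
\end{equation}
The first is the Lifshitz--Slyozov system, where $u$ is the monomer concentration. The second is the Lifshitz--Slyozov--Wagner equation. It neglects the mass of the monomers and governs the late stage of the first. Aggregates larger than $u(t)^{-3}$ grow and the others shrink, so that the total number $N(t)=\int_0^\infty f\,dx$ decreases as aggregates reach size zero. Lifshitz, Slyozov and Wagner predicted that $N$ decays like $1/t$ and that the rescaled distribution approaches one particular smooth profile.

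The Cauchy problem is well understood, for densities \cite{CG,Laurencot} and for measures \cite{NP00,NP05}. Calvo, Hingant and Yvinec \cite{CHY} extended the theory to non-smooth rates for which the flow enters at $x=0$, where a nucleation flux must be prescribed. As they point out, much less is known about large times; see \cite{CGV,CHY24,dCL} for several classes of rates and variants of the model. For \eqref{eq:transport} there is a one-parameter family of self-similar solutions, and the behavior of a solution depends on fine details of the distribution of its largest aggregates \cite{GMS,NP99}, as it does in the simplified model of \cite{CP}. Local and global stability results for data with regular tails were obtained in \cite{NP99,NVa,NVb,CN,CD}. Regarding rates, Dai and Pego \cite{DP} proved a time-averaged bound by the method of Kohn and Otto \cite{KO}, and Conlon \cite{Conlon} proved pointwise bounds under conditions on the tail.

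These results leave aside data with irregular tails. Niethammer and Pego \cite{NP99} showed that convergence to a self-similar solution fails for a dense set of data. They suggested that the dynamics might be chaotic, with a dense trajectory and a dense set of periodic solutions. They also left open whether $u(t)\to0$ whenever $N(t)\to0$ \cite[Section 3.2]{NP99}. For the solvable coagulation equations, questions of the first kind were settled by Menon and Pego \cite{MP}, who found coordinates in which the rescaled dynamics is a shift. Their method rests on the Laplace transform, and to our knowledge no counterpart was available for \eqref{eq:transport}.

We show here that the function $N$ itself is such a coordinate. The starting point is that, in the reversed time $s=T-t$, Eq.~\eqref{eq:transport} becomes an inflow problem of the type studied in \cite{CHY}:
\begin{equation}\label{eq:reversed}
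\frac{\partial g}{\partial s}+\frac{\partial}{\partial x}\big[(1-ux^{1/3})g\big]=0\,,\qquad g(s,0)=-N'(T-s)\,.
\end{equation}
Extinction plays the role of nucleation. We prescribe this flux, solve the problem from $T=\infty$, and determine when the solution exists. This yields every coarsening solution of the LSW equation exactly once. We do not address the different problem of computing $N$ from the tail of a given initial datum.

\subsection{Definitions and main results}

We describe distributions by their size ranking, as in \cite{NP00,NP05}. Let $\Xc$ be the set of nonincreasing, right-continuous, integrable functions $Z:(0,\infty)\to[0,\infty)$ that vanish for large arguments, and let $\Xc_\rho$ consist of those with integral $\rho$. The number $Z(m)$ is the size of the aggregate of rank $m$. The formula $\int h\,df=\int_{\{Z>0\}}h(Z(m))\,dm$ identifies $\Xc$ with the set of finite measures $f$ on $(0,\infty)$ with finite first moment. Bounded rankings correspond to measures with bounded support. Integrals without further indication are taken in $m\in(0,\infty)$, $\|\cdot\|$ is the $L^1$ norm, and $r_\pm=\max(\pm r,0)$.

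\begin{definition}[Solutions]
A \emph{trajectory} on an interval $I$ is a pair $(X,u)$, with $0\le u\in L^\infty_{loc}(I)$ and $X(t)=X(t,\cdot)\in\Xc$ for all $t\in I$, such that each $X(\cdot,m)$ is locally Lipschitz and satisfies
\[
\partial_tX=(uX^{1/3}-1)\mathbf 1_{\{X>0\}}\quad\text{for a.e. }t\,.
\]
It is an \emph{LSW solution} with mass $\rho>0$ if $\int X(t)=\rho$ on $I$, and an \emph{LS solution} with mass $\rho$ if $u(t)+\int X(t)=\rho$ on $I$.
\end{definition}

\begin{definition}[Records]
The \emph{record} of a trajectory is $N(t)=|\{m:X(t,m)>0\}|$. An \emph{admissible record} is a positive, nonincreasing, right-continuous function on a half-line, by default $[0,\infty)$, that tends to zero at infinity. A solution is \emph{coarsening} if its record is admissible and, in the LS case, $u(t)\to0$.
\end{definition}

Since $u$ is locally bounded, an aggregate that reaches size zero stays there, so every record is nonincreasing and right-continuous. The only global LSW solutions that do not coarsen are those with an atom at the top of their support. These converge to a single Dirac mass, see \cite[Section 3]{NP99} and Remark \ref{rem:atom}. Our first theorem classifies all the others.

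\begin{theorem}[Classification]\label{thm:class}
For every admissible record $N$ there is a critical mass $\rho_c(N)\in[0,\infty]$, depending only on $N$ near infinity, with the following properties.
\begin{enumerate}
\item An LSW solution with mass $\rho\in(0,\infty)$ and record $N$ exists if and only if $\rho\le\rho_c(N)$.
\item This solution is unique, and $X(t,m)$ is a nondecreasing function of $\rho$.
\end{enumerate}
\end{theorem}

In particular, the mass and the count of aggregates over time determine the initial distribution. The statement resembles the description of the equilibria of the Becker--D\"oring equations \cite{BCP}, with whole histories in place of equilibria.

To estimate the critical mass we introduce the surface energy $E(t)=\int X(t)^{2/3}$ and
\[
\ell(N)=\liminf_{t\to\infty}\,N(t)^{2/3}\int_0^tN(s)^{1/3}\,ds\,.
\]

\begin{theorem}[The possible coarsening laws]\label{thm:laws}
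For every admissible record,
\begin{equation}\label{eq:twosided}
\frac{8}{81}\,\ell(N)\le\rho_c(N)\le\frac{10}{9}\,\ell(N)\,.
\end{equation}
Thus $N$ is the record of some LSW solution if and only if $\ell(N)>0$. Moreover, every coarsening LSW solution with mass $\rho$ satisfies
\begin{equation}\label{eq:energy}
\liminf_{t\to\infty}\,E(t)^2\int_0^tE(s)\,ds\ge\frac9{10}\,\rho^3\,.
\end{equation}
\end{theorem}

\begin{remark}
Integrating \eqref{eq:energy} gives $\int_0^tE\ge c\rho\,t^{2/3}$ for large $t$, with $c$ universal. This implies the bound $\int_0^tE^2\gtrsim t^{1/3}$ of \cite{DP}, and it holds for all data of finite mass.

The theorem also settles which pointwise bounds hold in general for the mean size $\Lambda=\rho/N$. Any growth $\Lambda=o(t)$, however slow, occurs, because then $\ell(N)=\infty$. In the other direction, $\ell(N)>0$ forces $\Lambda=o(t^{3/2})$, and this is optimal. Indeed, let $h(t)\to\infty$ with $h=o(t^{3/2})$, and put $N=1/h(t_j)$ on $[t_j,t_{j+1})$. Then $\ell(N)=\infty$ if $t_j$ grows fast enough. So the linear bounds of \cite{Conlon} cannot be extended to all data.
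\end{remark}

Lifshitz and Slyozov argued that a distribution with an infinite tail is driven to the edge of the family of possible regimes. The next theorem is a version of this principle that needs neither self-similarity nor any regularity of the tail.

\begin{theorem}[Selection of the critical state]\label{thm:selection}
If an LSW solution on $[0,\infty)$ has an initial distribution with unbounded support, then its mass equals $\rho_c(N)$.
\end{theorem}

The transformation $X\mapsto\lambda^{-1}X(\lambda t,m)$ shows that $\rho_c(N(\lambda\,\cdot))=\rho_c(N)/\lambda$. Hence, in the situation of Theorem \ref{thm:selection}, no solution of the same mass can run through the same history faster by any factor $\lambda>1$.

We turn to the rescaled dynamics. For $\lambda>0$ put
\[
R_\lambda Z(m)=\lambda^{-1}Z(m/\lambda)\,,\qquad S_\lambda X(t)=R_\lambda X(\lambda t)\,.
\]
The map $R_\lambda$ is an isometry of $L^1$, and $S_\lambda X$ is a trajectory with field $\lambda^{1/3}u(\lambda t)$ and record $\lambda N(\lambda t)$. The LSW solutions on $(0,\infty)$ that are fixed by every $S_\lambda$ are classical, see \cite[Section 4]{NP99}. They have $u=\gamma t^{-1/3}$ with $\gamma\ge\gamma_*=(27/4)^{1/3}$, and $N=c/t$. The number of aggregates larger than $x$ is $N(t)F_\gamma(x/t)$, where
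\[
F_\gamma(z)=\exp\Big(-\int_0^z\frac{dy}{1+y-\gamma y^{1/3}}\Big)
\]
up to the first zero of the denominator, and $F_\gamma=0$ beyond it. The mass is $\rho=c\,\mu(\gamma)$, where $\mu(\gamma)=\int_0^\infty F_\gamma\,dz$ is strictly decreasing. The smooth profile of \cite{LS,Wagner} corresponds to $\gamma=\gamma_*$, and $\mu(\gamma_*)\approx0.167$.

Fix $\rho$, and let $\Ac_K$ be the set of LSW solutions on $(0,\infty)$ with mass $\rho$ such that $X(t,m)\le Kt$ and $N(t)\le K/t$. We say that $X_k\to X$ if $X_k(t)\to X(t)$ in $L^1$ for every $t>0$. Records are given the topology of $L^1_{loc}(0,\infty)$.

\begin{theorem}[The rescaled dynamics is a shift]\label{thm:shift}
Let $\rho>0$.
\begin{enumerate}
\item The set $\Ac_K$ is compact and invariant under $S_\lambda$. The map $X\mapsto N$ is a homeomorphism of $\Ac_K$ onto its image, and it conjugates $S_\lambda$ to the translation by $\log\lambda$ of the function $s\mapsto e^sN(e^s)$. If $K\ge1/2$, the image contains every admissible record on $(0,\infty)$ with $27\rho/4\le tN(t)\le K$.
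\item Let $X$ be a coarsening LSW solution on $[0,\infty)$ with mass $\rho$. Then $\{R_tX(t)\}_{t\ge1}$ is relatively compact in $L^1$ if and only if $N(t)=O(1/t)$. In that case all limit points of $S_\lambda X$ as $\lambda\to\infty$ lie in one set $\Ac_K$, and for any $\lambda_k\to\infty$ the sequence $S_{\lambda_k}X$ converges if and only if $\lambda_kN(\lambda_k\,\cdot)$ does.
\item For such a solution, $R_tX(t)$ converges in $L^1$ as $t\to\infty$ if and only if $tN(t)$ has a finite limit $c$. The limit is then the self-similar profile with $c\,\mu(\gamma)=\rho$, and $\rho_c(N)=c\,\mu(\gamma_*)$. In particular, the limit is the smooth profile exactly when $\rho=\rho_c(N)$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $(a_j)\in[0,1]^{\mathbb Z}$, the formula
\[
e^sN(e^s)=7\rho+\rho\sum_j a_j\big(\min(s-j,\,j+1-s)\big)_+
\]
defines an admissible record. So for large $K$ the map $S_e$ on $\Ac_K$ contains the shift on $[0,1]^{\mathbb Z}$, and its topological entropy is infinite.
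\end{remark}

The next result is set in the phase space of \cite{NP99}. Let $\Bc_\rho$ be the set of bounded $Z\in\Xc_\rho$ that vanish on $[1,\infty)$. With the uniform distance it is a complete metric space, on which the LSW equation is well posed \cite{NP00}. The \emph{shape} of a bounded ranking is $\widehat Z=R_{\sup Z}Z$, that is, the distribution rescaled by its largest size. Shapes form the set $\Sigma=\{Y\in\Xc_\rho:\sup Y=1\}$, which we equip with the $L^1$ distance. We call a solution \emph{periodic} if $R_\lambda X(T+\lambda t)=X(t)$ for some $T>0$, $\lambda>1$ and all $t\ge0$. Its shape is then periodic in the time variable $\log\sup X(t)$ used in \cite{NP99}.

\begin{theorem}[Chaos]\label{thm:chaos}
Consider the LSW equation with initial data in $\Bc_\rho$.
\begin{enumerate}
\item The initial data of periodic solutions are dense.
\item For every $Y\in\Sigma$, the data such that $\widehat X(T)=Y$ at some time $T$ are dense.
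\item For a dense $G_\delta$ set of data, every element of $\Sigma$ is a limit point of $\widehat X(t)$ as $t\to\infty$, and $\limsup_{t\to\infty}u(t)=\infty$ although $N(t)\to0$.
\end{enumerate}
\end{theorem}

This answers both questions of \cite{NP99} recalled above. By point 2, each self-similar profile also attracts a dense set of data. Finally, several of our results carry over to the system with monomers.

\begin{theorem}[The Lifshitz--Slyozov system]\label{thm:LS}
Let $\rho>0$.
\begin{enumerate}
\item Two coarsening LS solutions on $[0,\infty)$ with mass $\rho$, the same record and the same $u(0)$ have the same initial distribution.
\item Every such solution satisfies \eqref{eq:energy}, the bound $\rho\le\frac{10}9\ell(N)$, and points 2 and 3 of Theorem \ref{thm:shift}.
\item If $N$ is an admissible record and $\rho<\frac8{81}\ell(N)$, then for large $t_0$ there is a coarsening LS solution on $[t_0,\infty)$ with mass $\rho$ and record $N$.
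\end{enumerate}
\end{theorem}

\subsection{Outline and methods of proofs}

Section \ref{sec:linear} collects what we need about the equation with a given field. The proofs are in the Annex. Section \ref{sec:nonlinear} deals with the nonlinear inflow problem, which we first solve on a bounded time interval by a Schauder fixed point on $u$, as in \cite{CG,CHY}.

Aggregates compete for mass, so once the record is prescribed the backward flow preserves order and is an $L^1$ contraction. Reversing time in a competitive system is an idea of Hirsch \cite{Hirsch}, and the link between order, conservation and contraction is classical \cite{CT,Mierczynski}. Contraction alone does not give uniqueness from $T=\infty$, because two solutions could carry their mass at different ranks for all large times. We exclude this in Proposition \ref{prop:order}, using that the contraction rate is monotone in the rank. Existence comes from barriers, and nonexistence from a truncated moment of order $5/3$. For Theorem \ref{thm:selection} we build a barrier by averaging long-lived characteristics of a heavier solution.

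Theorems \ref{thm:shift} and \ref{thm:chaos} are proved in Section \ref{sec:long}, and Theorem \ref{thm:LS} in Section \ref{sec:LS}. Apart from the list of self-similar solutions, the only result on \eqref{eq:transport} that we import is the well-posedness theorem of \cite{NP00}, which is used for Theorem \ref{thm:chaos} alone.

\section{Overview of the linear problem}\label{sec:linear}

Along any trajectory we have $\partial_tX^{2/3}=\frac23(u-X^{-1/3})$ where $X>0$. Hence
\begin{equation}\label{eq:area}
X(t,m)^{2/3}\le X(s,m)^{2/3}+\frac23\int_s^tu\,dr\qquad\text{for }s\le t\,.
\end{equation}
Locally in time, $X$ and $\partial_tX$ are therefore dominated by a fixed integrable function with bounded support. This justifies the differentiations under the integral sign below. In particular
\begin{equation}\label{eq:mass}
\frac d{dt}\int X=u\int X^{1/3}-N\,.
\end{equation}
Given a record $N$ and a mass $\rho$, we always write
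\[
w(t)=(N(t)/\rho)^{1/3}\,.
\]
If $\int X\le\rho$, H\"older's inequality gives $\int X^{1/3}\le\rho w^2$ and $E\le\rho w$. For an LSW solution it follows from \eqref{eq:mass} that
\begin{equation}\label{eq:u}
u=N\Big/\int X^{1/3}\ \ge\ w\,,
\end{equation}
and we use this formula to define $u$ at every time. Upper bounds on $u$ will come from the implication
\begin{equation}\label{eq:lower}
\int_{\{X\le R\}}X\ge\frac\rho2\quad\Longrightarrow\quad\int X^{1/3}\ge\frac{\rho}{2R^{2/3}}\,.
\end{equation}

A \emph{barrier} for a field $u$ is a locally Lipschitz function $B\ge0$ with $B'\le uB^{1/3}-1$ a.e. It is then a barrier for any larger field.

\begin{lemma}\label{lem:char}
Let $0\le u\in L^\infty(t_0,T)$.
\begin{enumerate}
\item For each $z\ge0$ the equation $\xi'=u\xi^{1/3}-1$ has a unique nonnegative solution on $[t_0,T]$ with $\xi(T)=z$. It satisfies $0<\xi(t)\le z+T-t$ for $t<T$, and it is nondecreasing and $1$-Lipschitz in $z$.
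\item Let $\xi_u(t;\tau)$ be the solution that vanishes at time $\tau$, extended by zero for $t\ge\tau$. It is nondecreasing and $1$-Lipschitz in $\tau$.
\item If $u_k\to u$ weakly-$*$, the corresponding solutions converge uniformly in $t$.
\item If $(X,u)$ is a trajectory and $B$ is a barrier for $u$, then $(X(t,m)-B(t))_+$ is nondecreasing in $t$.
\end{enumerate}
\end{lemma}

By point 4, $X\le B$ as soon as this holds at the final time. If the record is admissible, every rank eventually vanishes, and so $X\le B$ on any half-line on which $B$ is a barrier.

\begin{lemma}\label{lem:closure}
Let $N$ be an admissible record on a half-line $I$. Let $(X_k,u_k)$ be trajectories on intervals that exhaust $I$, with records $N_k\to N$ a.e. Assume that $N_k$ and $u_k$ are bounded on compact subsets of $I$ uniformly for large $k$, and that
\[
\lim_{R\to\infty}\limsup_{k\to\infty}\int_{\{X_k(t)>R\}}X_k(t)=0\qquad\text{for every }t\in I\,.
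\]
Then, along a subsequence, $u_k\to u$ locally weakly-$*$ and $X_k(t)\to X(t)$ in $L^1$ for every $t\in I$, where $(X,u)$ is a trajectory with record $N$.
\end{lemma}

For LSW solutions with a fixed mass that are dominated, locally in time, by one integrable function, the bound on $u_k$ is automatic by \eqref{eq:u} and \eqref{eq:lower}. The limit is then an LSW solution with the same mass.

\section{The nonlinear problem}\label{sec:nonlinear}

\subsection{Uniqueness and ordering}

Let $(X,u)$ and $(Y,v)$ be two trajectories whose records agree a.e. on an interval, and put $\delta=X-Y$. For a.e. $t$ we have $\delta=0$ on $[N(t),\infty)$, while on $(0,N(t))$
\begin{equation}\label{eq:delta}
\partial_t\delta=q\,\delta+(u-v)Y^{1/3}\,,\qquad q=\frac{u}{X^{2/3}+X^{1/3}Y^{1/3}+Y^{2/3}}\,.
\end{equation}
The coefficient $q(t,m)$ is nonnegative and nondecreasing in $m$. Set
\[
D_\pm=\int\delta_\pm\,,\qquad J_\pm=\int q\,\delta_\pm\,,\qquad P_\pm=\int_{\{\pm\delta>0\}}Y^{1/3}\,.
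\]
These quantities are finite, because $q\delta=u(X^{1/3}-Y^{1/3})$. From \eqref{eq:delta},
\begin{equation}\label{eq:Dpm}
D_\pm'=J_\pm\pm(u-v)P_\pm\qquad\text{a.e.}
\end{equation}

\begin{lemma}\label{lem:contraction}
Assume that $X$ and $Y$ are both LSW solutions, with any masses, or both LS solutions with the same mass. Then $D=\min(D_+,D_-)$ satisfies
\begin{equation}\label{eq:D}
D'\ge\min(J_+,J_-)+(u-v)_+P_++(u-v)_-P_-\qquad\text{a.e.}
\end{equation}
In the LSW case both $D_+$ and $D_-$ are nondecreasing. In particular $\|X(t)-Y(t)\|$ is nondecreasing, and $X(T)\le Y(T)$ implies $X(t)\le Y(t)$ for $t\le T$.
\end{lemma}

\begin{proof}
We claim that $D'=D_+'$ a.e. on $\{u\ge v\}$ and $D'=D_-'$ a.e. on $\{u\le v\}$. In the LSW case $D_+-D_-$ is constant, so $D'=D_+'=D_-'$. In the LS case $u-v=D_--D_+$, so $D=D_+$ on the first set and $D=D_-$ on the second. The claim and \eqref{eq:Dpm} give \eqref{eq:D}, and the remaining assertions follow.
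\end{proof}

The next proposition is the central step of the paper.

\begin{prop}\label{prop:order}
In the situation of Lemma \ref{lem:contraction}, assume that the common record is admissible. Then at each time either $X(t)\le Y(t)$ or $Y(t)\le X(t)$.
\end{prop}

\begin{proof}
We must show that $D\equiv0$. Suppose that $D(t_1)=d>0$. The function $D$ is nondecreasing and bounded, so there is $t_0\ge t_1$ with $D(\infty)-D(t_0)<d/4$. Choose $\veps>0$ so small that the functions
\[
H_\pm(t)=\int_0^\veps\delta_\pm(t,m)\,dm
\]
satisfy $H_\pm(t_0)<d/4$.

Consider a time $t\ge t_0$ at which $H_+$ and $H_-$ are both at most $d/2$. Since $D_\pm(t)\ge d$, both $\delta_+$ and $\delta_-$ have integral at least $d/2$ on $(\veps,\infty)$. Hence $N(t)>\veps$ and, by the monotonicity of $q$,
\[
\min(J_+,J_-)\ge q(t,\veps)\,d/2\,.
\]
Using the monotonicity of $q$ again, now on $(0,\veps)$, we get for a.e. such $t$
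\[
H_\pm'\le q(t,\veps)H_\pm+(u-v)_\pm P_\pm\le\min(J_+,J_-)+(u-v)_\pm P_\pm\le D'\,.
\]
Up to the first time at which one of them reaches $d/2$, the functions $H_\pm$ therefore gain less than $d/4$. So there is no such time. It follows that $N(t)>\veps$ for all $t\ge t_0$, which contradicts $N(t)\to0$.
\end{proof}

\subsection{Existence of solutions}

We first solve \eqref{eq:reversed} on a bounded interval.

\begin{prop}\label{prop:backward}
Let $Z\in\Xc_\rho$, and let $N$ be nonincreasing and right-continuous on $[t_0,T]$ with $N(T)=|\{Z>0\}|$. There is a unique LSW solution on $[t_0,T]$ with record $N$ and $X(T)=Z$.
\end{prop}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:contraction}. Given a bounded field $u\ge0$, define $X_u$ as follows. For $m<N(T)$, let $X_u(\cdot,m)$ be the characteristic with value $Z(m)$ at time $T$. For $m\ge N(T)$, let $X_u(\cdot,m)=\xi_u(\cdot\,;\tau(m))$, where $\tau(m)=\inf\{t:N(t)\le m\}$. By Lemma \ref{lem:char} this is a trajectory with record $N$, and
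\[
X_u(t)\le\bar Z:=(Z+T-t_0)\mathbf 1_{(0,N(t_0))}\,.
\]
Choose $R$ with $\int_{\{\bar Z>R\}}\bar Z\le\rho/2$, put $\bar u=2R^{2/3}N(t_0)/\rho$, and define
\[
\Gamma(u)=\min\Big(\bar u,\ N\Big/\int X_u^{1/3}\Big)\,.
\]
The set $\{0\le u\le\bar u\}$ is convex, and it is compact and metrizable for the weak-$*$ topology. The map $\Gamma$ sends it into itself. It is continuous by Lemma \ref{lem:char} and dominated convergence, so it has a fixed point $u$ by the Schauder--Tychonoff theorem.

By \eqref{eq:mass}, $\int X_u(t)$ is nonincreasing, and hence it is at least $\rho$. Then \eqref{eq:lower} gives $N/\int X_u^{1/3}\le\bar u$. The truncation is therefore inactive, and the mass is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Point 2 follows from Proposition \ref{prop:order}, since the masses decide the direction of the inequality. Let $\rho_c(N)$ be the supremum of the masses of the LSW solutions with record $N$, or zero if there is none.

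Let $Y$ be such a solution, with mass $\rho'$, and let $\rho<\rho'$. Let $X_k$ be the solution on $[0,k]$ with record $N$ and $X_k(k)=(\rho/\rho')Y(k)$. By Lemma \ref{lem:contraction} we have $X_k\le Y$, so Lemma \ref{lem:closure} yields a solution with mass $\rho$ and record $N$.

If $0<\rho_c<\infty$, take solutions $X_k$ with masses increasing to $\rho_c$. They increase with $k$, so their fields decrease by \eqref{eq:u}. Also, $\sup_kX_k(t)$ is integrable by monotone convergence. Lemma \ref{lem:closure} then gives a solution with mass $\rho_c$.

Finally, Proposition \ref{prop:backward} extends any solution on $[t_0,\infty)$ to $[0,\infty)$ with any prescribed earlier record. Hence $\rho_c$ depends only on $N$ near infinity.
\end{proof}

\subsection{Criteria for the critical mass}

\begin{lemma}\label{lem:barrier}
Let $N$ be an admissible record on a half-line $I$, and let $B\ge\rho/N$ be a barrier for $w$ on $I$. Then there is an LSW solution on $I$ with mass $\rho$ and record $N$, and it satisfies $X\le B$.
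\end{lemma}

\begin{proof}
Exhaust $I$ by intervals $[t_k,k]$, and apply Proposition \ref{prop:backward} with final value $(\rho/N(k))\mathbf 1_{(0,N(k))}$. By \eqref{eq:u}, $B$ is a barrier for the resulting fields, so all these solutions lie below $B$. We conclude by Lemma \ref{lem:closure}.
\end{proof}

The next lemma says that the aggregates that were very large at the start carry almost no mass.

\begin{lemma}\label{lem:growth}
Let $(X,u)$ be a trajectory on $[0,\infty)$ with $N(t)\to0$ and $\int X(t)\to\rho>0$. Put $U(t)=\int_0^tu\,ds$ and, for fixed $\eta>0$,
\[
L_t=\{m:X(0,m)^{2/3}>\eta U(t)\}\,.
\]
Then $U(t)\to\infty$, and
\begin{equation}\label{eq:Lt}
\lim_{t\to\infty}\sup_{s\le t}\int_{L_t}X(s)=0\,,\qquad X(s,m)^{2/3}\le\big(\tfrac23+\eta\big)U(t)\quad\text{for }s\le t,\ m\notin L_t\,.
\end{equation}
Moreover,
\begin{equation}\label{eq:EU}
\liminf_{t\to\infty}\frac1{U(t)}\int_0^tE\,ds\ge\frac35\rho\,,\qquad\liminf_{t\to\infty}E(t)^2U(t)\ge\frac32\rho^2\,.
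\end{equation}
\end{lemma}

\begin{proof}
If $U$ were bounded, \eqref{eq:area} and dominated convergence would give $\int X(t)\to0$. So $U\to\infty$. On $L_t$, \eqref{eq:area} gives $X(s)\le(1+\frac2{3\eta})^{3/2}X(0)$ for $s\le t$, and $\int_{L_t}X(0)\to0$. This is the first part of \eqref{eq:Lt}. The second part is immediate from \eqref{eq:area}.

Now integrate the identity $\frac35\partial_sX^{5/3}=uX-X^{2/3}$ over $(0,t)\times L_t^c$. By \eqref{eq:Lt},
\[
\tfrac35\big(\tfrac23+\eta\big)(\rho+o(1))\,U(t)\ \ge\ \tfrac35\int_{L_t^c}X(t)^{5/3}\ \ge\ (\rho-o(1))\,U(t)-\int_0^tE\,ds\,.
\]
Also by \eqref{eq:Lt},
\[
\rho-o(1)\le\int_{L_t^c}X(t)\le\big((\tfrac23+\eta)U(t)\big)^{1/2}E(t)\,.
\]
Letting $t\to\infty$ and then $\eta\to0$ in these two estimates gives \eqref{eq:EU}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:laws}]
The product of the two inequalities in \eqref{eq:EU} is \eqref{eq:energy}. Since $E\le\rho^{2/3}N^{1/3}$, it implies $\ell(N)\ge9\rho/10$. This is the upper bound in \eqref{eq:twosided}.

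For the lower bound, let $\rho<\frac8{81}\ell(N)$. If the constant $W_0$ is large enough, the function $W(t)=W_0+\int_0^tw\,ds$ satisfies $w^2W\ge81/8$ for all $t\ge0$. Put
\begin{equation}\label{eq:B}
B=(2W/9)^{3/2}\,.
\end{equation}
Then $wB^{1/3}\ge3/2$. Hence $B'=\frac13wB^{1/3}\le wB^{1/3}-1$ and $B\ge w^{-3}=\rho/N$. Lemma \ref{lem:barrier} gives $\rho\le\rho_c(N)$.
\end{proof}

\subsection{Solutions with unbounded support}

\begin{remark}\label{rem:atom}
Suppose that an LSW solution on $[0,\infty)$ has $N(\infty)>0$. Then $u$ is bounded below by \eqref{eq:u}, and $X(t,m)\le\rho/m$. If two ranks $m<m'<N(\infty)$ had different sizes, their difference would grow exponentially, which is impossible. So $X(0)$ is constant on $(0,N(\infty))$. Conversely, ranks of equal size keep the same size, and the largest ones cannot disappear because mass is conserved. Thus $N(\infty)=|\{X(0)=\sup X(0)\}|$ in all cases, and unbounded data always coarsen. This is the argument of \cite[Proposition 3.1]{NP99}.
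\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:selection}]
Let $(X,u)$ be a coarsening solution with mass $\rho<\rho_c(N)$. We show that $X(0)$ is bounded. By Theorem \ref{thm:class} there is a solution $(Y,v)$ with the same record, with mass $\rho'=\rho+d>\rho$, and with $Y\ge X$. By \eqref{eq:u} we have $v\le u$. Let $U$ and $V$ be the primitives of $u$ and $v$ that vanish at zero.

\smallskip
\textit{Step 1. There is $\kappa>0$ such that $U\ge(1+\kappa)V$ for large times.}
We use the sets $L_t$ of Lemma \ref{lem:growth} for $Y$, with $\eta=1/6$. We integrate
\[
\tfrac35\partial_s\big(Y^{5/3}-X^{5/3}\big)=v(Y-X)-(u-v)X-\big(Y^{2/3}-X^{2/3}\big)
\]
over $(0,t)\times L_t^c$. On this set
\[
0\le\tfrac35\big(Y^{5/3}-X^{5/3}\big)\le Y^{2/3}(Y-X)\le\tfrac56V(t)(Y-X)\,.
\]
Writing $E_X$ and $E_Y$ for the two energies, we obtain
\begin{equation}\label{eq:gap}
\big(\tfrac d6-o(1)\big)V(t)\le\rho\,(U(t)-V(t))+\int_0^t(E_Y-E_X)\,ds\,.
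\end{equation}
Since $N\le\rho'v^3$ and $v\le u$,
\[
\int\big(Y^{1/3}-X^{1/3}\big)=\frac{N(u-v)}{uv}\le\rho'v(u-v)\,.
\]
For $a\ge b\ge0$ we have $(a^2-b^2)^2\le\frac43(a-b)(a^3-b^3)$. The Cauchy--Schwarz inequality, first in $m$ and then in time, gives
\[
\int_0^t(E_Y-E_X)\,ds\le\big(\tfrac43d\rho'\,V(t)(U(t)-V(t))\big)^{1/2}.
\]
Inserting this in \eqref{eq:gap} shows that $\liminf_{t\to\infty}(U-V)/V>0$.

\smallskip
\textit{Step 2. Construction of a barrier for $u$.}
Let $h=3/\kappa$. The function $V$ increases strictly to infinity, so we can define $t_k$ by $V(t_k)=e^{kh}$. We apply \eqref{eq:Lt} to $Y$ with $\eta=e^{-2h}$. For large $k$, not all the mass at time $t_{k+1}$ lies in $L_{t_{k+1}}$. So there is a rank $m_k$ with
\[
Y(t_{k+1},m_k)>0\,,\qquad Y(0,m_k)^{2/3}\le V(t_{k-1})\,.
\]
On $[t_{k-1},t_{k+1}]$ the function $A_k=Y(\cdot,m_k)^{2/3}$ satisfies $A_k'=\frac23(v-A_k^{-1/2})$, and $0<A_k\le2V$ by \eqref{eq:area}. Define
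\[
A=(1-\theta)A_k+\theta A_{k+1}\,,\qquad\theta=h^{-1}\log V-k\,,\qquad\text{on }[t_k,t_{k+1}]\,.
\]
This is a positive, locally Lipschitz function on a half-line. Since $a\mapsto a^{-1/2}$ is convex and $\theta'=v/(hV)$,
\[
A'\le\tfrac23\big(v-A^{-1/2}\big)+\frac{2v}h=\tfrac23\big((1+\kappa)v-A^{-1/2}\big)\,.
\]
Put $\tilde A=A+\frac23(U-(1+\kappa)V)$. By Step 1, $\tilde A\ge A$ on some half-line $[t_*,\infty)$, and there $\tilde A'\le\frac23(u-\tilde A^{-1/2})$. This means that $B=\tilde A^{3/2}$ is a barrier for $u$. Hence $X(t_*)\le B(t_*)$, and $X(0)\le B(t_*)+t_*$.
\end{proof}

\section{Long-time behavior}\label{sec:long}

\subsection{The rescaled dynamics}

We will use twice that $B(t)=t/2$ is a barrier for the field $\gamma_*t^{-1/3}$.

\begin{proof}[Proof of Theorem \ref{thm:shift}]
\textit{Step 1. Proof of point 1.}
LSW solutions satisfy $\|\partial_tX\|\le2N$. So on $\Ac_K$ our convergence is that of the metrizable space $\mathcal C((0,\infty);L^1)$. Let $X_k\in\Ac_K$. Then $\rho/(Kt)\le N_k(t)\le K/t$, and by Helly's theorem a subsequence of $N_k$ converges a.e. to an admissible record $N$. By Lemma \ref{lem:closure}, a further subsequence of $X_k$ converges to an element of $\Ac_K$ with record $N$. This proves that $\Ac_K$ is compact and that $X\mapsto N$ is continuous. This map is injective by Proposition \ref{prop:order}, so it is a homeomorphism onto its image. The invariance and the conjugacy follow from the formula for the record of $S_\lambda X$. If $tN(t)\ge27\rho/4$, then $w\ge\gamma_*t^{-1/3}$ and $\rho/N\le t/2$, so Lemma \ref{lem:barrier} applies with $B=t/2$.

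\smallskip
\textit{Step 2. Compactness implies $N=O(1/t)$.}
If $\{R_tX(t)\}$ is relatively compact, there are $m_0,x_0>0$ with $X(t,m_0/t)\ge x_0t$ for all large $t$. Otherwise zero would be a limit point, although the mass tends to $\rho$. For the rank $m=m_0/t$ and $s\in[t/2,t]$ we then have $X(s,m)\ge x_0t/2$ and $u(s)\ge w(t)$. Integrating the equation for $X^{2/3}$ over $[t/2,t]$ gives
\[
(\rho t/m_0)^{2/3}\ge X(t,m)^{2/3}\ge\frac t3\big(w(t)-(x_0t/2)^{-1/3}\big)\,.
\]
Hence $w(t)=O(t^{-1/3})$.

\smallskip
\textit{Step 3. End of the proof of point 2.}
Assume that $N=O(1/t)$. Then $E=O(t^{-1/3})$, and $U=O(t^{2/3})$ by \eqref{eq:EU}. By \eqref{eq:Lt} there is $K$ such that $N(t)\le K/t$ and
\begin{equation}\label{eq:tight}
\int_{\{X(t)>Kt\}}X(t)\to0\,.
\end{equation}
For large $t$, this and \eqref{eq:lower} give
\begin{equation}\label{eq:scale}
N(t)\ge\frac\rho{2Kt}\,,\qquad\int X(t)^{1/3}\ge c_0t^{-2/3}\,,
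\end{equation}
with $c_0>0$. Hence $u=O(t^{-1/3})$.

Given $\lambda_k\to\infty$, we can now apply Helly's theorem and Lemma \ref{lem:closure} to $S_{\lambda_k}X$. Along a subsequence, $\lambda_kN(\lambda_k\,\cdot)$ converges to an admissible record, and $S_{\lambda_k}X$ converges to a trajectory with that record and with constant mass $\rho$. By \eqref{eq:tight} the limit lies in $\Ac_K$. This gives the relative compactness. Since the two limits determine each other, one of the two full sequences converges if and only if the other does.

\smallskip
\textit{Step 4. Convergence to a profile.}
If $R_tX(t)$ converges, so does $S_\lambda X(t)=R_{1/t}R_{\lambda t}X(\lambda t)$ as $\lambda\to\infty$, and $N=O(1/t)$ by point 2. If instead $tN(t)$ has a finite limit, then $S_\lambda X$ converges by point 2. In both cases the limit is an LSW solution fixed by every $S_\lambda$. Its record is therefore $c/t$, with $c\,\mu(\gamma)=\rho$ for some $\gamma\ge\gamma_*$. The monotone functions $\lambda N(\lambda\,\cdot)$ converge to this continuous record, so they converge pointwise, and $tN(t)\to c$.

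\smallskip
\textit{Step 5. The critical mass when $tN(t)\to c>0$.}
By Step 4 and Theorem \ref{thm:laws}, $0<\rho_c\le c\,\mu(\gamma_*)$. Suppose that the last inequality is strict. Then the critical solution $(Y,v)$ converges to a profile with $\gamma>\gamma_*$, and $t^{1/3}v(t)\to\gamma$ by \eqref{eq:u}. Fix $\gamma'\in(\gamma_*,\gamma)$ and $t_0>0$ such that $v\ge\gamma't^{-1/3}$ on $[t_0,\infty)$. There is $z<1/2$ with $z\le\gamma'z^{1/3}-1$. Then $zt$ is a barrier for $v$, so $Y\le zt$ on $[t_0,\infty)$.

Let $(X_k,u_k)$ be the solution on $[t_0,k]$ with record $N$ and $X_k(k)=(1+\veps)Y(k)$. By Lemma \ref{lem:contraction} we have $X_k\ge Y$, and hence $\|X_k-Y\|=\veps\rho_c$. Since $X_k^{1/3}\le Y^{1/3}+(X_k-Y)^{1/3}$, H\"older's inequality gives
\[
\frac1{u_k}\le\frac1v+\Big(\frac{\veps\rho_c}N\Big)^{1/3}.
\]
For small $\veps$, independent of $k$, it follows that $u_k\ge\gamma_*t^{-1/3}$ and $X_k(k)\le k/2$. So $X_k\le t/2$. Lemma \ref{lem:closure} then produces a solution on $[t_0,\infty)$ with record $N$ and mass $(1+\veps)\rho_c$, which is impossible.
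\end{proof}

\subsection{Chaos}

We use the following result of Niethammer and Pego \cite{NP00}, stated also as \cite[Theorem 2.1]{NP99}. Each $Z\in\Bc_\rho$ is the initial value of a unique LSW solution on $[0,\infty)$, and for each $T$ the map $Z\mapsto X$ is locally Lipschitz from $\Bc_\rho$ to $\mathcal C([0,T];\Bc_\rho)$.

Step functions, that is, rankings with finitely many values, are dense in $\Bc_\rho$. The next lemma steers a small perturbation of a step function exactly onto a prescribed target.

\begin{lemma}\label{lem:steer}
Let $Z\in\Bc_\rho$ be a step function, let $n=|\{Z=\sup Z\}|$ and $b\ge\rho/n$, and put
\[
\Kc_b=\{Y\in\Xc_\rho:\ Y\le b\,,\ Y=0\text{ on }[n,\infty)\}\,.
\]
For all large $T$ there is a map $\Psi_T:\Kc_b\to\Bc_\rho$, which is $1$-Lipschitz for the $L^1$ norm, such that the solution starting from $\Psi_TY$ equals $Y$ at time $T$. Moreover,
\[
\lim_{T\to\infty}\ \sup_{Y\in\Kc_b}\|\Psi_TY-Z\|_\infty=0\,.
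\]
\end{lemma}

\begin{proof}
Let $(X^0,u^0)$ be the solution starting from $Z$. Its record $N^0$ takes finitely many values. By Remark \ref{rem:atom} there is $T_1$ such that $X^0(t)=(\rho/n)\mathbf 1_{(0,n)}$ for $t\ge T_1$. For $T>T_1$ and $Y\in\Kc_b$, Proposition \ref{prop:backward} gives a solution $(X,u)$ on $[0,T]$ with $X(T)=Y$ and with record $N^0$ on $[0,T)$. We put $\Psi_TY=X(0)$. The Lipschitz bound follows from Lemma \ref{lem:contraction}.

On $[T_1,T)$ we have $u\ge(n/\rho)^{1/3}\ge b^{-1/3}$. So the constant $b$ is a barrier and $X\le b$. For $m<m'<n$ it follows that
\[
\partial_t\big(X(t,m)-X(t,m')\big)\ge\frac1{3b}\big(X(t,m)-X(t,m')\big)\,.
\]
The oscillation of $X(T_1)$ on $(0,n)$ is thus at most $\veps_T=be^{-(T-T_1)/(3b)}$. Its mean there is $\rho/n$, so $\|X(T_1)-X^0(T_1)\|_\infty\le\veps_T$.

By Lemma \ref{lem:contraction}, $\|X(t)-X^0(t)\|\le\veps_T$ for $t\le T_1$. Hence the integrals of $X^{1/3}$ and $(X^0)^{1/3}$ differ by at most $\veps_T^{1/3}$. The latter is bounded below on $[0,T_1]$, so $|u-u^0|\le C\veps_T^{1/3}$ there for large $T$, with $C$ depending only on $Z$. Finally, \eqref{eq:delta} gives $\partial_t|X-X^0|\ge-|u-u^0|(X^0)^{1/3}$. Therefore $\|X(0)-Z\|_\infty\le\veps_T+C\veps_T^{1/3}$.
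\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chaos}]
In each density statement it is enough to approximate a step function $Z$. We keep the notation of Lemma \ref{lem:steer}.

\smallskip
\textit{Point 1.} Fix $\lambda>1/n$ and $b=\lambda(1+\sup Z)$. The set $\Kc_b$ is convex, and it is compact in $L^1$ by Helly's theorem. For large $T$, the continuous map $R_{1/\lambda}\Psi_T$ sends it into itself, so it has a fixed point $Y$ by Schauder's theorem. The solution starting from $\Psi_TY$ satisfies $R_\lambda X(T)=X(0)$. Then $t\mapsto R_\lambda X(T+\lambda t)$ is a solution with the same initial value as $X$, so it equals $X$. Thus $X$ is periodic, and $X(0)\to Z$ uniformly as $T\to\infty$.

\smallskip
\textit{Point 2.} Given $Y\in\Sigma$, choose $\lambda$ and then $b$ so large that $R_{1/\lambda}Y\in\Kc_b$. The solution starting from $\Psi_TR_{1/\lambda}Y$ has shape $Y$ at time $T$. Note that $T$ can be taken as large as we wish.

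\smallskip
\textit{Point 3.} Let $\{Y_j\}$ be dense in $\Sigma$. For $j,k\ge1$ consider the sets of initial data
\[
\mathcal G_{j,k}=\big\{\|\widehat X(t)-Y_j\|<1/k\text{ for some }t>k\big\}\,,\qquad
\mathcal G_k=\big\{u(t)>k\text{ for some }t>k\big\}\,.
\]
On $\Bc_\rho$ the map $Y\mapsto\widehat Y$ is continuous into $L^1$, and $Y\mapsto|\{Y>0\}|/\int Y^{1/3}$ is lower semicontinuous. By continuous dependence on the data, all these sets are open.

The set $\mathcal G_{j,k}$ is dense by the proof of point 2. For $\mathcal G_k$, take $b$ large and $Y\in\Kc_b$ positive on $(0,n)$, with almost all its mass on a very short interval, so that $\int Y^{1/3}<n/k$. The solution starting from $\Psi_TY$ has $u(T)>k$, so $\mathcal G_k$ is dense too.

By Baire's theorem, the intersection of all these sets is a dense $G_\delta$. For data in it, $\widehat X(t)$ accumulates at every point of $\Sigma$ and $\limsup u=\infty$. Finally, if $N(\infty)$ were positive, Remark \ref{rem:atom} would give $X\le\rho/N(\infty)$, and $u$ would be bounded by \eqref{eq:lower}. So $N(t)\to0$.
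\end{proof}

\section{The system with monomers}\label{sec:LS}

For an LS solution, \eqref{eq:mass} gives
\begin{equation}\label{eq:uLS}
u'=N-u\int X^{1/3}\ge\rho w^2(w-u)\,.
\end{equation}
So $u$ increases strictly while $u<w$. Since $w$ is nonincreasing, the inequality $u\ge w$ persists once it holds. If $w\to0$, it must hold from some time on.

\begin{proof}[Proof of Theorem \ref{thm:LS}]
\textit{Point 1.} By Proposition \ref{prop:order} the two initial rankings are ordered. They have the same integral, so they coincide.

\smallskip
\textit{Point 2.} Lemma \ref{lem:growth} applies, and it gives \eqref{eq:energy} and $\rho\le\frac{10}9\ell(N)$ as before. In Steps 2--4 of the proof of Theorem \ref{thm:shift}, we used about the mass of $X$ only that it is at most $\rho$ and tends to $\rho$. We used \eqref{eq:u} only to know that $u\ge w$ for large times, which we have just checked, and to deduce $u=O(t^{-1/3})$ from \eqref{eq:scale}. Here \eqref{eq:scale} gives
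\[
u'\le K/t-c_0t^{-2/3}u\,.
\]
There is $t_1$ such that $Ct^{-1/3}$ is a supersolution of this inequality on $[t_1,\infty)$ for every $C\ge2K/c_0$. So $u=O(t^{-1/3})$ again. Step 5 is a statement about $N$ alone.

\smallskip
\textit{Point 3.} A translation in time does not change $\ell(N)$. We may therefore take $t_0=0$ and assume that $w_0=w(0)$ satisfies
\begin{equation}\label{eq:small}
\tfrac32\rho w_0+\tfrac12w_0^2<\rho^2/8\,.
\end{equation}
Fix $T>0$. For $\theta\in[\rho/2,\rho]$ there is a trajectory on $[0,T]$ with record $N$ such that
\[
X(T)=\frac\theta{N(T)}\mathbf 1_{(0,N(T))}\,,\qquad u=\Big(\rho-\int X\Big)_+\,.
\]
It is obtained as in Proposition \ref{prop:backward}, with $\bar u=\rho$ and $\Gamma(u)=(\rho-\int X_u)_+$. For two such trajectories, \eqref{eq:Dpm} gives $\frac d{dt}\|X-Y\|\ge-C\|X-Y\|$. So the trajectory is unique, and $u(0)$ depends continuously on $\theta$.

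The free energy $G=\frac32E+\frac12u^2$ satisfies
\[
G'=-\int_{\{X>0\}}\big(uX^{1/3}-1\big)^2X^{-1/3}\le0\,.
\]
If $u(s)=w_0$ at some time $s$, then $E(s)\le\rho w_0$. By \eqref{eq:small} we get $G(s)<\rho^2/8$, and hence $u<\rho/2$ on $[s,T]$.

For $\theta=\rho/2$ we have $u(T)=\rho/2$. So $u$ never takes the value $w_0<\rho/2$, and $u(0)>w_0$. For $\theta=\rho$ we have $u\equiv0$. Hence there is $\theta$ for which $u(0)=w_0$. For this value, \eqref{eq:uLS} holds as long as $u>0$, and it gives $w\le u<\rho/2$ on $[0,T]$. In particular we have a true LS solution. It lies below the barrier \eqref{eq:B}, which does not depend on $T$.

Letting $T\to\infty$ in Lemma \ref{lem:closure}, we obtain an LS solution on $[0,\infty)$ with record $N$ and $u\le\rho/2$. Since $G$ is nonincreasing and $E\to0$, the field has a limit $u_\infty\le\rho/2$. We apply Lemma \ref{lem:growth} with the limiting mass $\rho-u_\infty>0$. It gives $U(t)=O(\int_0^tE\,ds)=o(t)$, so $u_\infty=0$.
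\end{proof}

\section{Annex: Proofs for the linear problem}

\begin{proof}[Proof of Lemma \ref{lem:char}]
Carath\'eodory's theorem gives a solution of $\xi'=u(\xi_+)^{1/3}-1$ with $\xi(T)=z$. It exists on all of $[t_0,T]$ because the right-hand side is sublinear. There is $r>0$ such that $\xi'\le-1/2$ wherever $\xi\le r$. If $\xi(t)\le0$ for some $t<T$, we would get $\xi(T)<0$. So $\xi>0$ on $[t_0,T)$. The upper bound follows from $\xi'\ge-1$.

Let $B$ be a barrier, and let $\zeta\ge0$ solve the equation wherever it is positive. On $\{\zeta>B\}$ we have
\[
(\zeta-B)'\ge u\big(\zeta^{1/3}-B^{1/3}\big)\ge0\,,
\]
which proves point 4. Solutions are themselves barriers. So the positive and negative parts of the difference of two solutions are nondecreasing in time, and this gives the rest of point 1. For $\tau<\tau'$ we have $0\le\xi_u(t;\tau')\le\tau'-\tau$ when $t\ge\tau$. Point 2 follows by applying point 1 with final time $\tau$.

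If $u_k\to u$ weakly-$*$, the solutions $\xi_k$ are uniformly bounded and uniformly Lipschitz. Any uniform limit of a subsequence satisfies the integral form of the equation with field $u$. Point 3 follows by uniqueness.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:closure}]
Extract a subsequence such that $u_k\to u$ locally weakly-$*$. Put
\[
\tau(m)=\inf\{t\in I:N(t)\le m\}<\infty\,,\qquad X(t,m)=\xi_u(t;\tau(m))\,,
\]
with $X(\cdot,m)=0$ if $\tau(m)=\inf I$. The function $\tau$ is nonincreasing and right-continuous, and by Lemma \ref{lem:char} so is $X(t,\cdot)$. Also, $X(t,m)>0$ exactly when $m<N(t)$.

Suppose that $m$ is not one of the countably many values that $N$ takes on a nontrivial interval. Then $N>m$ before $\tau(m)$ and $N<m$ after it. For a.e. $t_1<\tau(m)<t_2$ and for large $k$, the rank $m$ of $X_k$ is therefore alive at $t_1$ and extinct at $t_2$. By Lemma \ref{lem:char},
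\[
\xi_{u_k}(t;t_1)\le X_k(t,m)\le\xi_{u_k}(t;t_2)\,,
\]
where the lower bound is replaced by zero if $\tau(m)=\inf I$. Letting $k\to\infty$ and then $t_1,t_2\to\tau(m)$, we get $X_k(t,m)\to X(t,m)$ for every $t\in I$. The functions $X_k(t)$ are uniformly integrable and vanish outside a fixed bounded interval. By Vitali's theorem, $X(t)$ is integrable and $X_k(t)\to X(t)$ in $L^1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCP} J.~M. Ball, J.~Carr and O.~Penrose, The Becker--D\"oring cluster equations: basic properties and asymptotic behaviour of solutions, \emph{Comm. Math. Phys.} 104 (1986), 657--692.

\bibitem{CHY} J.~Calvo, E.~Hingant and R.~Yvinec, The initial-boundary value problem for the Lifshitz--Slyozov equation with non-smooth rates at the boundary, \emph{Nonlinearity} 34 (2021); arXiv:2004.01947.

\bibitem{CHY24} J.~Calvo, E.~Hingant and R.~Yvinec, Long-time asymptotic of the Lifshitz--Slyozov equation with nucleation, arXiv:2305.12560.

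\bibitem{CP} J.~Carr and O.~Penrose, Asymptotic behaviour of solutions to a simplified Lifshitz--Slyozov equation, \emph{Phys. D} 124 (1998), 166--176.

\bibitem{CG} J.-F. Collet and T.~Goudon, On solutions of the Lifshitz--Slyozov model, \emph{Nonlinearity} 13 (2000), 1239--1262.

\bibitem{CGV} J.-F. Collet, T.~Goudon and A.~Vasseur, Some remarks on large-time asymptotic of the Lifshitz--Slyozov equations, \emph{J. Stat. Phys.} 108 (2002), 341--359.

\bibitem{Conlon} J.~G. Conlon, Bounds on coarsening rates for the Lifschitz--Slyozov--Wagner equation, \emph{Arch. Ration. Mech. Anal.} 201 (2011), 343--375.

\bibitem{CD} J.~G. Conlon and M.~Dabkowski, On global asymptotic stability for the LSW model with subcritical initial data, arXiv:1810.09196.

\bibitem{CN} J.~G. Conlon and B.~Niethammer, On global stability for Lifschitz--Slyozov--Wagner like equations, arXiv:1112.0588.

\bibitem{CT} M.~G. Crandall and L.~Tartar, Some relations between nonexpansive and order preserving mappings, \emph{Proc. Amer. Math. Soc.} 78 (1980), 385--390.

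\bibitem{dCL} F.~da Costa and S.~Loin, Concentration and oscillations in an irreversible Lifshitz--Slyozov model, arXiv:2612.08896.

\bibitem{DP} S.~Dai and R.~L. Pego, Universal bounds on coarsening rates for mean-field models of phase transitions, \emph{SIAM J. Math. Anal.} 37 (2005), 347--371.

\bibitem{GMS} B.~Giron, B.~Meerson and P.~V. Sasorov, Weak selection and stability of localized distributions in Ostwald ripening, \emph{Phys. Rev. E} 58 (1998), 4213--4216.

\bibitem{Hirsch} M.~W. Hirsch, Systems of differential equations which are competitive or cooperative. I. Limit sets, \emph{SIAM J. Math. Anal.} 13 (1982), 167--179.

\bibitem{KO} R.~V. Kohn and F.~Otto, Upper bounds on coarsening rates, \emph{Comm. Math. Phys.} 229 (2002), 375--395.

\bibitem{Laurencot} Ph.~Lauren\c{c}ot, Weak solutions to the Lifshitz--Slyozov--Wagner equation, \emph{Indiana Univ. Math. J.} 50 (2001), 1319--1346.

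\bibitem{LS} I.~M. Lifshitz and V.~V. Slyozov, The kinetics of precipitation from supersaturated solid solutions, \emph{J. Phys. Chem. Solids} 19 (1961), 35--50.

\bibitem{MP} G.~Menon and R.~L. Pego, The scaling attractor and ultimate dynamics for Smoluchowski's coagulation equations, \emph{J. Nonlinear Sci.} 18 (2008), 143--190.

\bibitem{Mierczynski} J.~Mierczy\'nski, Strictly cooperative systems with a first integral, \emph{SIAM J. Math. Anal.} 18 (1987), 642--646.

\bibitem{NP99} B.~Niethammer and R.~L. Pego, Non-self-similar behavior in the LSW theory of Ostwald ripening, \emph{J. Stat. Phys.} 95 (1999), 867--902; arXiv:cond-mat/9808036.

\bibitem{NP00} B.~Niethammer and R.~L. Pego, On the initial-value problem in the Lifshitz--Slyozov--Wagner theory of Ostwald ripening, \emph{SIAM J. Math. Anal.} 31 (2000), 467--485.

\bibitem{NP05} B.~Niethammer and R.~L. Pego, Well-posedness for measure transport in a family of nonlocal domain coarsening models, \emph{Indiana Univ. Math. J.} 54 (2005), 499--530.

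\bibitem{NVa} B.~Niethammer and J.~J.~L. Vel\'azquez, Global stability and bounds for coarsening rates within the mean-field theory for domain coarsening, \emph{Comm. Partial Differential Equations} 31 (2006), 1679--1708.

\bibitem{NVb} B.~Niethammer and J.~J.~L. Vel\'azquez, On the convergence to the smooth self-similar solution in the LSW model, \emph{Indiana Univ. Math. J.} 55 (2006), 761--794.

\bibitem{Wagner} C.~Wagner, Theorie der Alterung von Niederschl\"agen durch Uml\"osen, \emph{Z. Elektrochem.} 65 (1961), 581--591.

\end{thebibliography}

\end{document}
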